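\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\disp}{disp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hopf}{Hopf}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\bbT}{{\mathbb T}}
\newcommand{\calK}{{\mathcal K}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\w}{\mathrm{w}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{corollary}[theorem]{\bf Corollary}

\begin{document}

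\title[Lipschitz maps and the Hopf invariant]{Localization principle for Lipschitz maps and the growth of the Hopf invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For even $n$, the number of homotopy classes of $L$-Lipschitz maps $S^{2n-1}\to S^n$ is known to be of order $L^{2n}$. We prove that it is asymptotic to a constant times $L^{2n}$, for arbitrary Riemannian metrics on both spheres, and we give a variational formula for the constant. Together with Gromov's theorem on the degree, this gives the leading term for every infinite homotopy group of a sphere. The proof rests on a localization principle: maps to $S^n$ constructed near different points can be assembled into one map with no asymptotic loss in the Lipschitz constant. We use this principle to describe all weak limits of rescaled pull-backs of the volume form of $S^n$ to a manifold of dimension less than $2n$.
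\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec.1}

\subsection{Lipschitz maps between spheres}

The $L$-Lipschitz maps between two closed Riemannian manifolds fall into a finite number $\nu(L)$ of homotopy classes. The problem of finding the asymptotic behavior of $\nu(L)$ as $L\to\infty$ was raised by M.~Gromov \cite{Gr78,GrBook}. A recent survey is \cite{Pansu}.

Consider maps $S^m\to S^n$. By Serre's finiteness theorem, $\nu(L)$ is bounded except in two cases. The first one is $m=n$. Here Gromov found the leading term \cite[Chapter 2]{GrBook}: the largest degree of an $L$-Lipschitz map from a closed oriented $n$-manifold $M$ to $S^n$ is
\begin{equation}
(c_n+o(1))\vol(M)L^n,
\label{degree}
\end{equation}
where $c_n>0$ does not depend on $M$. The second case is $m=2n-1$ with $n$ even, where the role of the degree is played by the Hopf invariant. Here Gromov proved that
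$$
C^{-1}L^{2n}\leq\nu(L)\leq CL^{2n},\quad L\geq1.
$$
To our knowledge, it has remained open whether $L^{-2n}\nu(L)$ converges. We show that it does, and we identify the limit.

Throughout, $n\geq2$, the sphere $S^n$ carries an arbitrary fixed Riemannian metric, and $\omega$ is its volume form normalized by $\int\omega=1$. By $M$ we denote a closed connected oriented Riemannian manifold of dimension $m$. Suppose that $m=2n-1$ and $H^n(M;\bbR)=0$. For a bounded closed $n$-form $\beta$ on $M$, put
$$
\calH(\beta)=\int_M\alpha\wedge\beta,\quad\text{where } d\alpha=\beta.
$$
The Hopf invariant of a Lipschitz map $f:M\to S^n$ is given by Whitehead's formula \cite{Wh}, $\Hopf(f)=\calH(f^*\omega)$.

\subsection{Main result}

Let $f:\bbR^m\to S^n$ be a smooth $1$-Lipschitz map which is periodic with respect to $R\bbZ^m$ for some $R>0$. The mean value of $f^*\omega$ is a constant $n$-form on $\bbR^m$. We denote by $\calK_m$ the closure of the set of all such mean values, and we set $\calK_m=\{0\}$ for $m<n$.

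We will see that for $n\leq m\leq 2n-1$ the compact set $\calK_m$ is a neighborhood of zero invariant under $O(m)$. It can therefore be regarded as a set of $n$-forms on each tangent space of $M$. Put
$$
\calB(M)=\{\beta\text{ is an $n$-form of class }L^\infty:\ d\beta=0,\ \beta(x)\in\calK_m\text{ for a.e. }x\in M\}.
$$

\begin{theorem}\label{HOPF}
Let $n$ be even, $\dim M=2n-1$ and $H^n(M;\bbR)=0$. Then the maxima
\begin{equation}
h_\pm=\max\{\pm\calH(\beta):\beta\in\calB(M)\}
\label{hpm}
\end{equation}
are attained and positive, and the following statements hold.
\begin{enumerate}[\rm(i)]
\item
As $L\to\infty$,
$$
\max\{\pm\Hopf(f): f:M\to S^n\text{ is $L$-Lipschitz}\}=h_\pm L^{2n}+o(L^{2n}).
$$
\item
Let $M$ be $S^{2n-1}$ with any Riemannian metric. Then the least Lipschitz constant $\ell(\mathfrak a)$ of a map in the class $\mathfrak a\in\pi_{2n-1}(S^n)$ satisfies
\begin{equation}
\ell(\mathfrak a)=(1+o(1))\bigl(\abs{\Hopf(\mathfrak a)}/h_\pm\bigr)^{1/(2n)},
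\quad \Hopf(\mathfrak a)\to\pm\infty.
\label{ell}
\end{equation}
In particular,
\begin{equation}
\lim_{L\to\infty}L^{-2n}\nu(L)=\frac{t_n}{e_n}(h_++h_-),
\label{count}
\end{equation}
where $t_n$ is the order of the kernel and $e_n\bbZ$ is the image of the homomorphism $\Hopf:\pi_{2n-1}(S^n)\to\bbZ$.
\end{enumerate}
\end{theorem}

By \cite{Adams}, $e_n=1$ for $n=2,4,8$, and $e_n=2$ otherwise. Theorem~\ref{HOPF} is deduced from the next result, in which $n$ may have either parity. The symbol $\wto$ means weak-$*$ convergence of a bounded family in $L^\infty$.

\begin{theorem}\label{LIMITS}
Let $n\leq m\leq2n-1$, and let $\beta$ be a bounded $n$-form on $M$. The following conditions are equivalent.
\begin{enumerate}[\rm(i)]
\item
There are $L_j\to\infty$ and $L_j$-Lipschitz maps $f_j:M\to S^n$ such that $L_j^{-n}f_j^*\omega\wto\beta$.
\item
$\beta\in\calB(M)$.
\item
There are $L$-Lipschitz maps $f_L:M\to S^n$, defined for all $L\geq1$, such that $L^{-n}f_L^*\omega\wto\beta$ as $L\to\infty$.
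\end{enumerate}
\end{theorem}

\subsection{Localization principle}

The dilatation $\dil f$ of a map is the supremum of its local Lipschitz constants. Let $\calL\subset[1,\infty)$ be an unbounded set, and let $\beta$ be a bounded closed $n$-form on an open set $U$. We define the \emph{cost} $\Lambda_\calL(\beta;U)$ as the infimum of all $\lambda$ for which there exist maps $f_L:U\to S^n$, $L\in\calL$, with
$$
\dil f_L\leq\lambda L,\qquad L^{-n}f_L^*\omega\wto\beta\quad\text{as } L\to\infty.
$$
The \emph{local cost} $\Lambda_\calL(\beta;x)$ is the infimum of $\Lambda_\calL(\beta;U)$ over the neighborhoods $U$ of $x$. If $\calL=[1,\infty)$, we omit the subscript.

\begin{theorem}\label{LOCAL}
Let $n\leq m\leq2n-1$. For every bounded closed $n$-form $\beta$ on $M$ and every $\calL$,
$$
\Lambda_\calL(\beta;M)=\sup_{x\in M}\Lambda_\calL(\beta;x).
$$
\end{theorem}

\subsection{Discussion}

The proof of Theorem~\ref{LOCAL} has a topological and a metric part. The topological part shows that two maps with almost the same flux can be joined across a thin shell, at the price of multiplying the dilatation in the shell by a constant. For an integral energy this loss would be negligible, but for the Lipschitz constant it is not. The metric part removes the loss. We construct a $(1+\eps)$-Lipschitz map $M\to M$, close to the identity, whose dilatation is at most $\eps$ on the preimage of the shell. In particular, this map contracts the directions tangent to the shell, which is possible because the preimage is strongly corrugated.

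Theorem~\ref{LIMITS} requires a further argument. We do not know whether $\calK_m$ is convex, so we cannot reduce the problem to smooth forms by mollification. The Lebesgue differentiation theorem takes care of $\beta$ outside a set of small measure, but that set has no geometric structure. We stretch it in one direction by means of the Monge--Amp\`ere equation. After this, $\beta$ looks there like a form in $m-1$ variables, and we can use induction on the dimension.

For $n=2$ the set $\calK_3$ is a round ball, and \eqref{hpm} involves no unknown quantity other than Gromov's constant $c_2$; see Section~\ref{sec.3d}. We do not compute $c_n$ or, in general, the shape of $\calK_m$. We also give no estimate of the remainders.

\subsection{Related work}

Recent work in quantitative homotopy theory determines growth rates up to constant factors. Chambers, Dotterrer, Manin and Weinberger \cite{CDMW} constructed homotopies of linear size by rounding cochains and using the finiteness of homotopy groups. Manin's shadowing principle \cite{Manin} extends this method to all simply connected targets. Lemma~\ref{flux} below is an elementary instance of their ideas, and we include its proof for completeness. Weak limits of rescaled pull-backs were used by Berdnikov and Manin \cite{BM}. For spheres, Theorem~\ref{LIMITS} may be viewed as a shadowing principle with the sharp constant.

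For general spaces, a power law need not hold. Logarithmic factors occur in the number of homotopy classes \cite{MW} and in the largest degree of a self-map \cite{BGM}. For the $3$-energy of maps $S^3\to S^2$, the order of growth with the Hopf invariant was found by Rivi\`ere \cite{Riv}.

The corrugation in Lemma~\ref{compress} is in the spirit of Nash and Kuiper \cite{Nash,Kuiper}. The device used in Lemma~\ref{stretch}, a convex function with a small gradient and a large Hessian on a given small set, is not new. We recall it from work on null sets and on positive matrix fields, where it is attributed to G.~Alberti; compare \cite{DT}.

\subsection{The structure of the paper}

Theorem~\ref{LOCAL} is proved in Section~\ref{sec.2}. In Section~\ref{sec.3} we apply it to limit forms and prove Theorem~\ref{LIMITS}. Section~\ref{sec.4} contains the proof of Theorem~\ref{HOPF} and a discussion of three-manifolds.

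\subsection{Some notation}

We write $\bbT^m=\bbR^m/\bbZ^m$ and $Q_0=(0,1)^m$. The open $w$-neighborhood of a set $E$ is denoted by $E_w$. For a map $\Phi$ of a space to itself, $\disp\Phi=\sup_x\dist(\Phi(x),x)$. For a form $\beta$ in coordinates, $\beta(x_0+rx)$ is the form obtained by substituting $x_0+rx$ in the coefficients; it differs from the pull-back by the factor $r^n$. The coboundary operator is denoted by $\delta$. In Sections~\ref{sec.2} and \ref{sec.3} we always assume that $n\leq m\leq2n-1$.

\section{Proof of localization principle}\label{sec.2}

\subsection{Preliminaries}

Let $U$ be an open subset of $M$ or a bounded open subset of $\bbR^m$. Put
$$
\norm{\gamma}_\w=\sup\Bigl\{\Bigl\lvert\int_U\langle\gamma,\varphi\rangle\Bigr\rvert:\ \varphi\in C_0^\infty,\ \abs{\varphi}+\abs{\nabla\varphi}\leq1\Bigr\}.
$$
By the Arzel\`a--Ascoli theorem, this norm metrizes weak-$*$ convergence on bounded subsets of $L^\infty(U)$. We will use four standard facts.

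(P1) A Lipschitz map to $S^n$ can be uniformly approximated by smooth maps with almost the same dilatation. If $f_j\to f$ uniformly and the dilatations are bounded, then $f_j^*\omega\wto f^*\omega$. Hence $f^*\omega$ is closed, and Stokes' formula holds for Lipschitz maps.

(P2) There is a linear operator $P$ on the bounded closed $n$-forms on $Q_0$ such that $dP\gamma=\gamma$. It preserves smoothness and is bounded from $L^p$ to $W^{1,p}$ for $1<p<\infty$; see \cite{IL}. Taking $p>m$, we see that $\gamma_j\wto\gamma$ implies $P\gamma_j\to P\gamma$ uniformly. On $M$, Hodge theory gives an operator with the same properties on exact forms.

(P3) Call a Lipschitz map $\Phi$ \emph{regular} if it is a smooth submersion on an open set of full measure. Then $\Phi^*$ is well defined on bounded forms, is weak-$*$ continuous on bounded sets and takes closed forms to closed forms. Moreover, $(f\circ\Phi)^*\omega=\Phi^*f^*\omega$.

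(P4) Let $\Phi_0$, $\Phi_1$ be maps from $U$ to $M$ or to $\bbR^m$, with dilatations at most $2$ and at a small uniform distance $\theta$ from each other. For smooth closed $\gamma$, the homotopy formula gives
\begin{equation}
\norm{\Phi_1^*\gamma-\Phi_0^*\gamma}_\w\leq C\theta\norm{\gamma}_\infty.
\label{homot}
\end{equation}
By approximation, this holds for bounded closed $\gamma$ if the maps are regular. Likewise,
$\norm{(f\circ\Phi_1)^*\omega-(f\circ\Phi_0)^*\omega}_\w\leq C\theta(\dil f)^n$
for Lipschitz $f$.

\begin{lemma}\label{basic}
\begin{enumerate}[\rm(i)]
\item
Suppose that for every $\eps>0$ and all sufficiently large $L\in\calL$ there is a map $f:U\to S^n$ with $\dil f\leq(\lambda+\eps)L$ and $\norm{L^{-n}f^*\omega-\beta}_\w\leq\eps$. Then $\Lambda_\calL(\beta;U)\leq\lambda$. In particular, the cost is lower semicontinuous with respect to $\norm{\cdot}_\w$.
\item
If $\Phi:V\to U$ is regular, then $\Lambda(\Phi^*\beta;V)\leq\dil\Phi\cdot\Lambda(\beta;U)$.
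\item
We have $\Lambda(t^n\beta;U)=t\Lambda(\beta;U)$ for $t>0$. In $\bbR^m$, the forms $\beta(x)$ and $\beta(x_0+rx)$ have the same cost $\Lambda$ on corresponding sets.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $\eps$ tend to zero slowly as $L\to\infty$; for the remaining bounded set of $L$, use constant maps. For (ii), use $f_L\circ\Phi$ and (P3). The first claim in (iii) is obtained by replacing $f_L$ with $f_{tL}$. The second follows from the first and from (ii).
\end{proof}

We also need a folding construction. Let $\beta$ be a bounded closed form near a closed cube in $\bbR^m$. After rescaling, the cube is $[0,1/2]^m$. The map
\begin{equation}
F:\bbT^m\to[0,1/2]^m,\qquad F(x)=(\dist(x_1,\bbZ),\dots,\dist(x_m,\bbZ)),
\label{fold}
\end{equation}
is regular. Thus $F^*\beta$ is a closed extension of $\beta$ from the cube to $\bbT^m$. Its values are obtained from those of $\beta$ by reflections.

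\subsection{Maps with prescribed fluxes}

Let $X$ be a finite complex of unit cubes glued isometrically along faces. For a Lipschitz map $h:X\to S^n$, the fluxes $a_h(\sigma)=\int_\sigma h^*\omega$ through the $n$-cells form a real cocycle.

\begin{lemma}\label{flux}
Let $\dim X\leq2n-1$, let $A\subset X$ be a subcomplex, and let $h:X\to S^n$ be a Lipschitz map with $\dil(h|_A)\leq K$. Suppose that $a=a_h+\delta b$, where the real cochain $b$ vanishes on $A$ and $\norm{a}_\infty\leq K$. Then there is a map $f:X\to S^n$ such that
$$
f|_A=h|_A,\qquad \dil f\leq C(K),\qquad a_f=a+\delta e,\quad \norm{e}_\infty\leq1.
$$
The constant $C(K)$ does not depend on $X$, $A$ or $h$.
\end{lemma}

\begin{proof}
We begin with a single cell. Let $u:[0,1]^j\to S^n$ be a Lipschitz map whose dilatation on the boundary is at most $K'$. Then there is a map $v$ with the same boundary values and $\dil v\leq C(j,K')$. Moreover, $v$ can be chosen homotopic to $u$ relative to the boundary in two cases: if $\pi_j(S^n)$ is finite, and if $j=n$ and $\abs{\int u^*\omega}\leq K'$.

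Indeed, the possible boundary values form a precompact set in the uniform metric. Choose a sufficiently fine finite net in this set. The boundary value of $u$ is joined to an element of the net by a geodesic homotopy of bounded dilatation. It remains to fix a Lipschitz extension of each element of the net. In the two cases above only finitely many relative homotopy classes of extensions can occur, and we fix an extension in each of them.

Now apply this to the cells outside $A$ of dimensions $j=1,\dots,n-1$ in turn. After each step, extend the homotopy to $X$, keeping it stationary on $A$. All homotopies can be taken Lipschitz. We obtain a map $h'$ of bounded dilatation on $A\cup X^{(n-1)}$. By Stokes' formula, $a_{h'}=a_h+\delta b'$, where $b'(\sigma)$ is the flux swept out by the $(n-1)$-cell $\sigma$. The cochain $b'$ vanishes on $A$.

Let $k(\sigma)$ be the integer part of $b(\sigma)-b'(\sigma)$. Consider a homotopy of $h'$ which is stationary on $A\cup X^{(n-2)}$, and during which each $(n-1)$-cell $\sigma$ sweeps out the flux $k(\sigma)$ and returns to its initial position. It is obtained from the constant homotopy by inserting a sphere of the appropriate degree in $\sigma\times[0,1]$. Extend this homotopy to $X$. The resulting map $h''$ agrees with $h'$ on $A\cup X^{(n-1)}$, and
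$$
a_{h''}=a+\delta e,\qquad e=b'+k-b,\qquad\norm{e}_\infty\leq1.
$$
In particular, its fluxes are bounded by $K+2n$.

We can therefore continue the process for $j=n$. We can also continue it for $n<j\leq2n-2$, since $\pi_j(S^n)$ is then finite \cite{Serre}. These steps do not change the fluxes. The cells of dimension $2n-1$ are not faces of other cells. On them we take any extension of bounded dilatation, without preserving the homotopy class.
\end{proof}

\begin{lemma}\label{rough}
For every bounded closed $n$-form $\beta$ on $M$,
$$
\Lambda(\beta;M)\leq C(M)\norm{\beta}_\infty^{1/n}.
$$
If $\beta$ is a bounded closed form on an open set $U\subset\bbR^m$, then $\Lambda(\beta;x)\leq C_0\norm{\beta}_{L^\infty(U)}^{1/n}$ for all $x\in U$, where $C_0=C(\bbT^m)$.
\end{lemma}

\begin{proof}
The second statement follows from the first by folding. For the first, heat regularization and Lemma~\ref{basic} allow us to assume that $\beta$ is smooth and $\norm{\beta}_\infty\leq1$.

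Since $m\leq2n-1$, every class in $H^n(M;\bbZ)$ has a non-zero multiple induced by a map to $S^n$; see \cite[Chapter V]{Serre}. The induced classes form a group. Indeed, they are dual to framed submanifolds of dimension $m-n<m/2$, and two such submanifolds can be made disjoint. So the induced classes form a full lattice in $H^n(M;\bbR)$. Consequently, there are smooth maps $h_L$ such that $h_L^*\omega$ is cohomologous to $L^n\beta+\zeta_L$, where $\zeta_L$ is harmonic and $\norm{\zeta_L}_\infty\leq C(M)$.

Fix a smooth triangulation of $M$ and split each simplex barycentrically into cubes. Divide every cube into $k^m$ equal cubes, where $k=\lceil L\rceil$, and let $X$ be the resulting complex, rescaled to have unit cells. The cocycle
$$
a(\sigma)=\int_\sigma(L^n\beta+\zeta_L)
$$
is bounded by a constant depending only on $M$. Lemma~\ref{flux} with $A=\varnothing$ and $h=h_L$ yields a map $f_L:M\to S^n$ with $\dil f_L\leq C(M)L$ and $a_{f_L}=a+\delta e$.

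Let $R$ be an $n$-dimensional coordinate rectangle in one of the original cubes. It lies within distance $O(1/L)$ of a rectangle $R'$ composed of cells of $X$. Since $\partial R'$ consists of $O(L^{n-1})$ cells, Stokes' formula gives
$$
\int_Rf_L^*\omega=\int_{R'}f_L^*\omega+O(L^{n-1})=L^n\int_R\beta+O(L^{n-1}),
$$
uniformly in $R$. Integrating over the transverse coordinates, we see that the integrals of the coefficients of $L^{-n}f_L^*\omega$ over boxes converge to those of $\beta$. Hence $L^{-n}f_L^*\omega\wto\beta$.
\end{proof}

\subsection{Gluing in a thin shell}

\begin{lemma}\label{glue}
Let $Q=[0,1]^m$. Suppose that the maps $f_L,g_L:Q\to S^n$, $L\in\calL$, have dilatations $O(L)$ and that $L^{-n}(f_L^*\omega-g_L^*\omega)\wto0$. Then for large $L\in\calL$ there are maps $Q\to S^n$ of dilatation $O(L)$ which coincide with $g_L$ on $\partial Q$ and with $f_L$ outside an $o(1)$-neighborhood of $\partial Q$.
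\end{lemma}

\begin{proof}
We drop the index $L$. Divide $Q$ into $k^m$ cells, where $k=\lceil L\rceil$. For an $(n-1)$-cell $\sigma$, put $c(\sigma)=\int_\sigma P(f^*\omega-g^*\omega)$. By (P1) and (P2),
$$
\delta c=a_f-a_g,\qquad \norm{c}_\infty=k^{1-n}\,o(L^n)=o(L).
$$
Choose a positive integer $N=o(L)$ with $N\geq\norm{c}_\infty$. Rescale $Q$ to $[0,k]^m$, so that $f$ and $g$ have bounded dilatations. Set $Q'=[N,k-N]^m$ and $A=\partial Q\cup Q'$, and define
$$
\chi(\sigma)=\min\{1,\dist(\sigma,\partial Q)/N\},\qquad a=a_g+\delta(\chi c).
$$
The values of $\chi$ on a cell and on its faces differ by $O(1/N)$. Hence $a=a_g+\chi(a_f-a_g)+O(1)$ is bounded. Also, $a=a_g$ on $\partial Q$ and $a=a_f$ on $Q'$.

Since $Q$ is contractible, $f$ and $g$ are homotopic. So there is a Lipschitz map $h:Q\to S^n$ equal to $g$ on $\partial Q$ and to $f$ on $Q'$. The cocycle $a-a_h$ vanishes on $A$, and
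$$
H^n(Q,A;\bbR)\cong H^{n-1}(S^{m-1};\bbR).
$$
If $m>n$, this group is zero. If $m=n$, the class of $a-a_h$ is determined by the sum of its values. In this case we insert a sphere of suitable degree in $h$ on one cell outside $A$, so that the sum lies in $[0,1)$. We then subtract this sum from the value of $a$ on the same cell.

In both cases $a=a_h+\delta b$ with $b$ vanishing on $A$. It remains to apply Lemma~\ref{flux} and to scale back.
\end{proof}

\subsection{Compression of hypersurfaces}

A Lipschitz map $\Phi$ of a manifold to itself will be called an \emph{$\eps$-compression} of a closed set $E$ if
$$
\dil\Phi\leq1+\eps,\qquad \dil\bigl(\Phi|_{\Phi^{-1}(E_w)}\bigr)\leq\eps
$$
for some $w>0$. We refer to $w$ as its \emph{width}. The set $E$ is \emph{compressible} if for all $\eps,\theta>0$ it has an $\eps$-compression with $\disp\Phi\leq\theta$.

\begin{lemma}\label{compress}
A finite union of compact subsets of smooth hypersurfaces in $M$ is compressible.
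\end{lemma}

\begin{proof}
Below $\eps$ is small. It suffices to construct $C\eps$-compressions with $C$ independent of $\eps$ and $\theta$.

\emph{Step 1: the line $t=0$ in the $(t,s)$-plane.}
Let $\Gamma$ be the curve $t=\sin(s/\eps^2)$. The set where $\abs{\cos(s/\eps^2)}\leq\eps$ has density at most $\eps$. So we can choose a smooth function $\eta(s)$ such that $\eta(s)-s$ is periodic, $0\leq\eta'\leq1+3\eps$, and $\eta'=0$ on this set. Regard $\eta$ as a function on the plane. Its derivative with respect to the arc length along $\Gamma$ is at most $2\eps$.

Let $D$ be the distance to $\Gamma$, and let $\pi$ be the nearest point projection onto $\Gamma$. Choose $\rho<1$ so that $\pi$ is smooth and has dilatation at most $2$ on the set $\{D<\rho\}$. On this set,
$$
\abs{\nabla(\eta\circ\pi)}\leq4\eps,\qquad\abs{\eta\circ\pi-\eta}\leq2D.
$$
Take a logarithmic cut-off function $\zeta$ with $0\leq\zeta\leq1$ and $\abs{\zeta'(D)}\leq\eps/D$, equal to $0$ for $D\geq\rho/2$ and to $1$ for $D\leq\rho'$, where $\rho'>0$ is small. Put
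$$
v=\eta+\zeta(D)(\eta\circ\pi-\eta).
$$
Then $\abs{\nabla v}\leq1+5\eps$ everywhere, $\abs{\nabla v}\leq4\eps$ for $D<\rho'$, and $v=\eta(s)$ for $\abs{t}\geq2$.

Let $G$ be the continuous odd function with $G'=\eps^3$ for $\abs{t}<2$ and $G'=1$ for $\abs{t}>2$. Define
$$
u(t,s)=G(t)-\eps^3\sin(s/\eps^2),\qquad\phi=(u,v).
$$
For $\abs{t}<2$ we have $\abs{\nabla u}\leq2\eps$. For $\abs{t}>2$ the differential of $\phi$ differs from the diagonal matrix with entries $1,\eta'$ by at most $\eps$. Hence $\dil\phi\leq1+7\eps$.

If $\abs{u}<\eps^3\rho'$, then $\abs{t}<2$ and $\abs{t-\sin(s/\eps^2)}<\rho'$. Thus $D<\rho'$, and the dilatation of $\phi$ on this set is at most $6\eps$. So $\phi$ is a $7\eps$-compression of the line. Its displacement is finite, and conjugation by a homothety makes it arbitrarily small.

\emph{Step 2: compositions.}
Suppose that maps $\Phi_1,\dots,\Phi_N$ and numbers $w_1,\dots,w_N>0$ are chosen successively so that
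\begin{equation}
\disp\Phi_j\leq2^{-j}\min\{\theta,w_1,\dots,w_{j-1}\}.
\label{succ}
\end{equation}
Put $\Phi=\Phi_N\circ\dots\circ\Phi_1$. Then $\disp\Phi\leq\theta$, and $\Phi(x)$ is within $w_j/2$ of $\Phi_j\circ\dots\circ\Phi_1(x)$. If $\Phi_j$ is an $\eps$-compression of $E^j$ of width $w_j$, it follows that $\Phi$ has dilatation at most $\eps(1+\eps)^N$ on the preimage of the $w_j/2$-neighborhood of $E^j$. Therefore a finite union of compressible sets is compressible.

\emph{Step 3: the hyperplane $x_m=0$ in $\bbR^m$.}
For $j=1,\dots,m-1$, let $\Phi_j$ act as the map of Step~1 in the variables $(t,s)=(x_m,x_j)$ and as the identity in the other variables. Let $w_j$ be the width of this planar map, and arrange that \eqref{succ} holds. Then $\dil\Phi\leq1+C\eps$.

Suppose that the last coordinate of $\Phi(x)$ is less than $\frac12\min_jw_j$ in absolute value. By Step~2, each of the planar maps is applied at a point where its dilatation is at most $7\eps$. The coordinate $x_j$, $j<m$, is not changed after $\Phi_j$, and the coordinate $x_m$ is changed last by $\Phi_{m-1}$. So every coordinate of $\Phi$ has gradient at most $C\eps$ near $x$. Thus the hyperplane is compressible.

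\emph{Step 4: a compact subset $E$ of a hypersurface in $M$.}
For small $r$, choose a maximal $r$-separated set $\{y_j\}\subset E$. Each ball $B(y_j,4r)$ has a $(1+\eps)$-bi-Lipschitz chart which takes $E\cap B(y_j,4r)$ into a hyperplane. These balls have multiplicity at most $N_0=N_0(m)$.

Let $0\leq\chi_j\leq1$ be a smooth function equal to $1$ on $B(y_j,2r)$ and supported in $B(y_j,3r)$. In the chart, put $\Phi_j=\id+\chi_j(\Phi-\id)$, where $\Phi$ is an $\eps$-compression of the hyperplane. If $\disp\Phi$ is small enough, then $\Phi_j$ is a $C\eps$-compression of $E\cap\overline{B(y_j,r)}$, equal to the identity outside $B(y_j,3r)$.

Compose these maps as in Step~2, with $\theta<r/2$. Near any given point, at most $N_0$ factors differ from the identity. So the composition is a $C'\eps$-compression of $E$, where $C'$ depends only on $m$. Together with Step~2, this proves the lemma.
\end{proof}

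\subsection{Proof of Theorem~\ref{LOCAL}}

The inequality $\geq$ is obvious. Let $\lambda>\sup_x\Lambda_\calL(\beta;x)$. Cover $M$ by the interiors of closed coordinate cubes $Q_1,\dots,Q_N$ such that near each $Q_i$ there are maps $f_L^i$ with
$$
\dil f^i_L\leq\lambda L,\qquad L^{-n}(f_L^i)^*\omega\wto\beta.
$$
By Lemma~\ref{rough}, there are also maps $g_L^0:M\to S^n$ of dilatation $O(L)$ with the same limit form.

For $i=1,\dots,N$, define $g_L^i$ as $g_L^{i-1}$ outside $Q_i$. Inside $Q_i$, define it by applying Lemma~\ref{glue} to $f_L^i$ and $g_L^{i-1}$. The shell has measure $o(1)$, so the limit form is still $\beta$. The final maps $g_L=g_L^N$ satisfy $\dil g_L\leq KL$ for some $K$. Outside an $o(1)$-neighborhood of $S=\bigcup_i\partial Q_i$, they coincide locally with one of the maps $f_L^i$.

Let $0<\eps<\min\{1,\lambda/K\}$. By Lemma~\ref{compress}, there is an $\eps$-compression $\Phi$ of $S$, of some width $w$, with $\disp\Phi\leq\eps$. On $\Phi^{-1}(S_w)$, the dilatation of $g_L\circ\Phi$ is at most $K\eps L\leq\lambda L$. For large $L$, its dilatation near any other point is at most $(1+\eps)\lambda L$. By (P4),
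$$
\norm{L^{-n}(g_L\circ\Phi)^*\omega-\beta}_\w\leq CK^n\eps+o(1).
$$
Since $K$ does not depend on $\eps$, Lemma~\ref{basic}(i) gives $\Lambda_\calL(\beta;M)\leq\lambda$. \qed

\section{Applications of localization principle: limit forms}\label{sec.3}

\subsection{Plan of the approach}

We first show that, for a constant form, a realization along one sequence $L_j$ yields a realization for all $L$. This gives the implication (i)$\Rightarrow$(ii) in Theorem~\ref{LIMITS}. The implication (ii)$\Rightarrow$(iii) is reduced to the following statement.

\begin{theorem}\label{torus}
If $\beta\in\calB(\bbT^m)$, then $\Lambda(\beta;\bbT^m)\leq1$.
\end{theorem}

To prove it, we approximate $\beta$ by forms whose local cost is almost $1$ at \emph{every} point, and then use Theorem~\ref{LOCAL}. The approximation is constructed by means of Lemmas~\ref{patch} and \ref{stretch}.

\subsection{Constant forms}

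\begin{lemma}\label{const}
Let $\xi$ be a constant $n$-form on $\bbR^m$.
\begin{enumerate}[\rm(i)]
\item
If $\xi\in\calK_m$ and $A:\bbR^l\to\bbR^m$ is linear with $\norm{A}\leq1$, then $\Lambda(A^*\xi;U)\leq1$ for every bounded open $U\subset\bbR^l$.
\item
If $\Lambda_\calL(\xi;U)\leq1$ for some $\calL$ and some non-empty open $U$, then $\xi\in\calK_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By lower semicontinuity, we may assume that $\xi$ is the mean value of $f^*\omega$ for a smooth periodic $1$-Lipschitz map $f$. Then $f^*\omega=\xi+d\eta$ with a smooth periodic $\eta$. For $f_L(x)=f(LAx)$, the form $L^{-n}f_L^*\omega-A^*\xi$ is the differential of a form of size $O(1/L)$. So it tends weakly to zero.

(ii) By translation, $\Lambda_\calL(\xi;x)\leq1$ at every point of $\bbT^m$. Fix $\lambda>1$. Theorem~\ref{LOCAL} and (P1) give smooth maps $f_L:\bbT^m\to S^n$, $L\in\calL$, with $\dil f_L\leq\lambda L$, such that the mean value of $L^{-n}f_L^*\omega$ tends to $\xi$. The maps $x\mapsto f_L(x/(\lambda L))$ are periodic and $1$-Lipschitz. Hence $\lambda^{-n}\xi\in\calK_m$. Now let $\lambda\to1$.
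\end{proof}

Combining the two parts of the lemma, and using also Lemma~\ref{rough}, we obtain the properties of $\calK_m$ announced in the introduction.

\begin{corollary}\label{Kprop}
The set $\calK_m$ is a neighborhood of zero. If $l\leq2n-1$ and $A:\bbR^l\to\bbR^m$ is linear with $\norm{A}\leq\lambda$, then $A^*\calK_m\subset\lambda^n\calK_l$. In particular, $\calK_m$ is star-shaped and $O(m)$-invariant.
\end{corollary}

\begin{lemma}\label{necess}
Let $\lambda\geq1$. If $\Lambda_\calL(\beta;U)\leq\lambda$, then $\beta(x)\in\lambda^n\calK_m$ for a.e. $x\in U$.
\end{lemma}

\begin{proof}
Replacing $\beta$ with $\lambda^{-n}\beta$ and $\calL$ with $\lambda\calL$, we may assume that $\lambda=1$. Use normal coordinates centered at a Lebesgue point of $\beta$. As $r\to0$, the forms $\beta(ry)$ tend to $\beta(0)$ in $L^1$ on the unit ball. If the maps $f_L$ realize $\beta$, then the maps $y\mapsto f_L(ry)$ realize $\beta(ry)$ with the parameter $rL$ in place of $L$. The metric in the chart tends to the Euclidean one as $r\to0$.

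Choose $r_j\to0$ and then $L_j\in\calL$ large enough. We find that $\beta(0)$ has cost at most $1$ on the unit ball along the sequence $r_jL_j\to\infty$. Now apply Lemma~\ref{const}(ii).
\end{proof}

\subsection{Replacement on a grid}

Divide $\bbT^m$ into cubes $Q=x_Q+rQ_0$ of side $r=1/k$. For a form $\beta$ on $\bbT^m$, put $\beta_Q(y)=\beta(x_Q+ry)$, $y\in Q_0$. We call $Q$ \emph{$(\lambda,\tau)$-good} for $\beta$ if there is a closed form $\gamma_Q$ on $Q_0$ such that
$$
\Lambda(\gamma_Q;Q_0)\leq\lambda,\qquad\norm{\beta_Q-\gamma_Q}_\w<\tau.
$$
The other cubes are called \emph{bad}.

\begin{lemma}\label{patch}
For every sufficiently small $\eps>0$ there is $\tau>0$ with the following property. Let $1\leq\lambda\leq2$, let $\beta\in\lambda^n\calB(\bbT^m)$ and let $r=1/k$. Then there is a form $\widetilde\beta\in((1+\eps)\lambda)^n\calB(\bbT^m)$ such that $\norm{\widetilde\beta-\beta}_\w\leq Cr$ and
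$$
\Lambda(\widetilde\beta;x)\leq(1+\eps)\lambda
$$
at every point $x$ at distance greater than $r$ from all the cubes which are not $(\lambda,\tau)$-good. The constant $C$ does not depend on $\eps$, $\beta$ or $r$.
\end{lemma}

\begin{proof}
Let $S\subset\bbT^m$ be the union of the coordinate hyperplanes. By Lemma~\ref{compress}, there is an $\eps$-compression $\Phi$ of $S$, of some width $w<1/2$, with $\disp\Phi\leq\eps$.

We may assume that $\Phi$ is regular. To see this, start with a smaller $\eps$, mollify $\Phi-\id$, and approximate the result in $C^1$ by a trigonometric polynomial. This preserves the required properties, with a smaller width. The Jacobian of the new map is a trigonometric polynomial with mean value $1$, so it is non-zero a.e.

Lift $\Phi$ to $\bbR^m$ and put $\Phi_r(x)=r\Phi(x/r)$. This defines a regular $\eps$-compression of the union $S^r\subset\bbT^m$ of the boundaries of the grid cubes. It has width $wr$, and $\disp\Phi_r\leq\eps r$.

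Fix $\chi\in C_0^\infty(Q_0)$, $0\leq\chi\leq1$, equal to $1$ at distance at least $w/2$ from $\partial Q_0$. Let $K_0$ be the largest norm of an element of $2^n\calK_m$. If $Q$ is good, then $\gamma_Q$ takes values in $\lambda^n\calK_m$ by Lemma~\ref{necess}. Thus $\abs{\gamma_Q-\beta_Q}\leq2K_0$. Put $\alpha_Q=P(\gamma_Q-\beta_Q)$. By (P2), we can choose $\tau$, depending only on $\chi$, so that
$$
\abs{\alpha_Q}\leq1,\qquad\abs{d\chi\wedge\alpha_Q}\leq1.
$$
Define $\beta'$ by leaving $\beta$ unchanged on the bad cubes and by setting
$$
\beta'_Q=\beta_Q+d(\chi\alpha_Q)=(1-\chi)\beta_Q+\chi\gamma_Q+d\chi\wedge\alpha_Q
$$
on the good ones. Then $\beta'-\beta$ is the differential of a form bounded by $r$. In particular, $\beta'$ is closed. Also, $\abs{\beta'}\leq K_0+1$. Put $\widetilde\beta=\Phi_r^*\beta'$. By \eqref{homot}, $\norm{\widetilde\beta-\beta}_\w\leq Cr$.

On the open set $\Phi_r^{-1}(S^r_{wr})$ we have $\abs{\widetilde\beta}\leq\eps^n(K_0+1)$. For small $\eps$, it follows that on this set $\widetilde\beta$ takes values in $\calK_m$ and, by Lemma~\ref{rough}, has local cost at most $1$.

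Let $x$ be any other point, and let $Q$ be the cube containing $\Phi_r(x)$. Near $\Phi_r(x)$, the form $\beta'$ equals $\beta$ if $Q$ is bad, and equals the rescaled form $\gamma_Q$ if $Q$ is good. In either case, Corollary~\ref{Kprop} shows that $\widetilde\beta\in((1+\eps)\lambda)^n\calK_m$ a.e. near $x$. If $x$ is at distance greater than $r$ from the bad cubes, then $Q$ is good, and the bound on the local cost follows from Lemma~\ref{basic}(ii),(iii).
\end{proof}

\subsection{Stretching a set of small measure}

\begin{lemma}\label{stretch}
For all $\eps,s>0$ there is $\mu>0$ with the following property. For every compact set $E\subset\bbT^m$ of measure less than $\mu$, there is a diffeomorphism $\Psi$ of $\bbT^m$ such that
$$
\dil\Psi\leq1+\eps,\qquad\disp\Psi\leq\eps,
$$
the matrix $D\Psi$ is symmetric and positive everywhere, and its least eigenvalue is at most $s$ on $\Psi^{-1}(E)$.
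\end{lemma}

\begin{proof}
Let $E'\subset[0,1]^m$ be the lift of $E$, and let $B$ be a fixed ball containing $[-2,3]^m$. Choose a smooth positive function $g$ on $\overline B$ with $g\geq s^{-m}$ on $E'$ and $\int_Bg\leq2s^{-m}\mu$. By \cite{CNS}, the problem
$$
\det D^2\varphi_0=g\ \text{ in }B,\qquad\varphi_0=0\ \text{ on }\partial B
$$
has a smooth convex solution. On $E'$, the largest eigenvalue of $D^2\varphi_0$ is at least $1/s$.

The set $\nabla\varphi_0(B)$ has volume $\int_Bg$ and contains a ball of radius $\max\abs{\varphi_0}/\operatorname{diam}B$. Hence $\abs{\varphi_0}\leq Cs^{-1}\mu^{1/m}$. By convexity, a bound of the same form holds for $\nabla\varphi_0$ on $[-1,2]^m$.

Fix $\chi\in C_0^\infty((-1,2)^m)$ with $\chi\geq0$ and $\chi=1$ near $[0,1]^m$. Put
$$
\varphi(x)=\sum_{k\in\bbZ^m}(\chi\varphi_0)(x+k).
$$
With $\theta=Cs^{-1}\mu^{1/m}$, we have $\abs{\nabla\varphi}\leq\theta$ and $D^2\varphi\geq-\theta I$ everywhere. On $E'$ we have $D^2\varphi\geq D^2\varphi_0-\theta I$.

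If $\theta<1$, then $x\mapsto x+\nabla\varphi(x)$ is the gradient of a uniformly convex function, and so it induces a diffeomorphism of $\bbT^m$. Let $\Psi$ be its inverse. Since $D\Psi=(I+D^2\varphi)^{-1}\circ\Psi$, all the claims hold when $\mu$ is small enough.
\end{proof}

\subsection{Putting things together}

\begin{proof}[Proof of Theorem~\ref{torus}]
We use induction on $m$. By the folding \eqref{fold} and Lemma~\ref{basic}(iii), the statement in dimension $m-1$ has the following consequence.
\begin{itemize}
\item[$(*)$]
A closed form on $\bbR^{m-1}$ with values in $\lambda^n\calK_{m-1}$ has cost at most $\lambda$ on every bounded open set.
\end{itemize}
For $m=n$, statement $(*)$ is trivial, because there are no non-zero $n$-forms on $\bbR^{n-1}$. So we may assume $(*)$.

Fix a small $\eps>0$ with $(1+\eps)^3\leq2$, and let $\tau$ be given by Lemma~\ref{patch}. Choose $s>0$ with $C_1s<\tau$, where $C_1$ is the constant in \eqref{flat} below; it does not depend on $\eps$. Let $\mu$ be given by Lemma~\ref{stretch}.

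\emph{Step 1.}
By the continuity of translations in $L^1$,
$$
\sum_Q\frac1{\abs{Q}}\int_Q\int_Q\abs{\beta(x)-\beta(y)}\,dx\,dy\to0,\quad r\to0,
$$
where the sum is over the grid cubes of side $r$. Thus, except for cubes of total measure $o(1)$, the form $\beta_Q$ is within $\tau$ in $L^1(Q_0)$ of a constant form $\beta(y)\in\calK_m$. By Lemma~\ref{const}(i), these cubes are $(1,\tau)$-good.

Choose $r\leq\eps$ so small that the closed $r$-neighborhood $E$ of the bad cubes has measure less than $\mu$. Lemma~\ref{patch} gives a form $\beta_1\in(1+\eps)^n\calB(\bbT^m)$ with
$$
\norm{\beta_1-\beta}_\w\leq C\eps,\qquad\Lambda(\beta_1;x)\leq1+\eps\quad\text{for }x\notin E.
$$

\emph{Step 2.}
Let $\Psi$ be the diffeomorphism of Lemma~\ref{stretch}, and put $\beta_2=\Psi^*\beta_1$. Then $\beta_2\in(1+\eps)^{2n}\calB(\bbT^m)$ and $\norm{\beta_2-\beta_1}_\w\leq C\eps$. Set $\lambda=(1+\eps)^3$. We claim that for sufficiently small $\rho$, \emph{all} grid cubes of side $\rho$ are $(\lambda,\tau)$-good for $\beta_2$.

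Let $O$ be the open set where the least eigenvalue of $D\Psi$ is less than $2s$. If $x\notin O$, then $\Psi(x)\notin E$, and so $\Lambda(\beta_2;x)\leq(1+\eps)^2<\lambda$. Hence $\bbT^m$ is covered by $O$ and by finitely many open sets on which the cost of $\beta_2$ is at most $\lambda$. For small $\rho$, every closed grid cube lies in one of these sets. If this set is not $O$, the cube is good with $\gamma_Q=(\beta_2)_Q$.

Suppose now that $\overline Q\subset O$. Lift all objects to $\bbR^m$ and put
$$
\Psi_Q(y)=\rho^{-1}\bigl(\Psi(x_Q+\rho y)-\Psi(x_Q)\bigr),\qquad
\widehat\beta(z)=\beta_1(\Psi(x_Q)+\rho z).
$$
Then $(\beta_2)_Q=\Psi_Q^*\widehat\beta$. Let $A$ be obtained from $D\Psi(x_Q)$ by replacing one least eigenvalue with zero. Its image is a hyperplane $H$, and $\norm{A}\leq1+\eps$. For small $\rho$, uniformly in $Q$,
\begin{equation}
\abs{\Psi_Q(y)-Ay}\leq3\sqrt m\,s,\quad y\in Q_0.
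\label{close}
\end{equation}

By Fubini's theorem, there is a vector $v$ with $\abs{v}<s$ such that almost every point of $H+v$ is a Lebesgue point of $\widehat\beta$, with value in $(1+\eps)^n\calK_m$. Let $\gamma$ be the restriction of $\widehat\beta(\cdot+v)$ to $H$. It is the bounded a.e. limit of the restrictions of the mollifications of $\widehat\beta(\cdot+v)$. Hence $\gamma$ is closed. By Corollary~\ref{Kprop}, it takes values in $(1+\eps)^n\calK_{m-1}$.

The map $A:Q_0\to H$ is a submersion. So $(*)$ and Lemma~\ref{basic}(ii) show that $\gamma_Q=A^*\gamma$ has cost at most $(1+\eps)^2$ on $Q_0$. Now apply \eqref{homot} to the maps $\Psi_Q$ and $y\mapsto Ay+v$ and to the mollifications of $\widehat\beta$. Using \eqref{close} and passing to the limit, we get
\begin{equation}
\norm{(\beta_2)_Q-\gamma_Q}_\w\leq C_1s<\tau.
\label{flat}
\end{equation}
Here $C_1$ depends only on $m$ and on the size of $2^n\calK_m$. The claim is proved.

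\emph{Step 3.}
Apply Lemma~\ref{patch} to $\beta_2$, on a grid of sufficiently small side $\rho\leq\eps$. This time there are no bad cubes. We obtain a closed form $\beta_3$ with $\norm{\beta_3-\beta}_\w\leq C\eps$ and with local cost at most $(1+\eps)^4$ at every point. By Theorem~\ref{LOCAL}, $\Lambda(\beta_3;\bbT^m)\leq(1+\eps)^4$. It remains to let $\eps\to0$ and to use Lemma~\ref{basic}(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{LIMITS}]
Clearly, (iii) implies (i). A weak limit of closed forms is closed, so Lemma~\ref{necess} shows that (i) implies (ii).

Assume (ii), and fix $x\in M$. In a $(1+\eps)$-bi-Lipschitz chart around $x$, the form $\beta$ takes values in $(1+\eps)^n\calK_m$. By folding and Theorem~\ref{torus}, its Euclidean cost on a small cube around $x$ is at most $1+\eps$. Hence $\Lambda(\beta;x)\leq(1+\eps)^2$. Since $\eps$ and $x$ are arbitrary, Theorem~\ref{LOCAL} yields $\Lambda(\beta;M)\leq1$.

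For $0<t<1$, the form $t^n\beta$ therefore has cost less than $1$. So it is realized by a family of $L$-Lipschitz maps. Letting $t\to1$ slowly as $L\to\infty$, we obtain (iii).
\end{proof}

\section{Applications of localization principle: the Hopf invariant}\label{sec.4}

\subsection{Proof of Theorem~\ref{HOPF}(i)}

By Theorem~\ref{LIMITS} and Lemmas~\ref{basic}(i) and \ref{necess}, the set $\calB(M)$ is weak-$*$ compact. By (P2), the functional $\calH(\beta)=\int P\beta\wedge\beta$ is weak-$*$ continuous on bounded sets of closed forms. Hence the maxima \eqref{hpm} are attained.

For even $n$, the bilinear form $\int\alpha\wedge d\alpha'$ on smooth $(n-1)$-forms supported in a coordinate ball is symmetric and non-zero. A reflection of the ball changes its sign. Thus $\calH$ takes both signs on bounded closed forms. Since $\calK_m$ is a neighborhood of zero, it follows that $h_\pm>0$.

Let $f_j$ be $L_j$-Lipschitz maps with $L_j\to\infty$. Any subsequence of $L_j^{-n}f_j^*\omega$ has a further subsequence converging weakly to some form $\beta$, and $\beta\in\calB(M)$ by Theorem~\ref{LIMITS}. Along this subsequence,
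$$
\pm L_j^{-2n}\Hopf(f_j)\to\pm\calH(\beta)\leq h_\pm.
$$
This proves the upper bound. For the lower bound, apply Theorem~\ref{LIMITS}(iii) to a maximizer in \eqref{hpm}. We obtain $L$-Lipschitz maps $f_L^\pm$, defined for all $L$, with
\begin{equation}
\Hopf(f_L^\pm)=\pm h_\pm L^{2n}+o(L^{2n}).
\label{extremal}
\end{equation}
This completes the proof. \qed

\subsection{Proof of Theorem~\ref{HOPF}(ii)}

We need Gromov's estimate
\begin{equation}
\ell(\mathfrak a)\leq C\bigl(1+\abs{\Hopf(\mathfrak a)}^{1/(2n)}\bigr),
\label{gromov}
\end{equation}
whose proof we recall. The Whitehead square $[\iota,\iota]$ of the identity of $S^n$ has Hopf invariant $\pm2$ and generates a subgroup of finite index. So $\mathfrak a=q[\iota,\iota]+\mathfrak a_0$, where $\mathfrak a_0$ belongs to a fixed finite set. Write $q=ab+c$ with integers $a,b,c$ of size $O(\abs{q}^{1/2})$. Then
$$
\mathfrak a=[a\iota,b\iota]+[c\iota,\iota]+\mathfrak a_0.
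$$
A self-map of $S^n$ of degree $a$ can be chosen with dilatation $O(\abs{a}^{1/n})$. This gives \eqref{gromov}.

The lower bound in \eqref{ell} follows from part (i). For the upper bound, let $\Hopf(\mathfrak a)\to\pm\infty$ and put $L=(\abs{\Hopf(\mathfrak a)}/h_\pm)^{1/(2n)}$. By \eqref{extremal}, the class $\mathfrak b=\mathfrak a-[f_L^\pm]$ has Hopf invariant $o(L^{2n})$. By \eqref{gromov}, $\ell(\mathfrak b)=o(L)$.

Fix $\eps>0$ and a point $x_0\in M$. There is a $(1+\eps)$-Lipschitz map $\Theta:M\to M$, homotopic to the identity, which collapses a small ball $B$ around $x_0$ to its center. Indeed, in normal coordinates, collapse the ball of radius $\eps r/4$ and stretch the rest of the ball of radius $r$ linearly along the radii, with $r$ small. The ball $B$ does not depend on $L$.

The map $f_L^\pm\circ\Theta$ is constant on $B$. Replace it on $B$ by a representative of $\mathfrak b$ with the same constant boundary value. The base point can be adjusted by a rotation of $S^n$, so this representative may be taken with dilatation $o(L)$. The new map belongs to the class $\mathfrak a$ and has dilatation at most $(1+\eps)L$ for large $L$. This proves \eqref{ell}.

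Finally, each element of $e_n\bbZ$ is the Hopf invariant of exactly $t_n$ classes. Hence \eqref{count} follows from \eqref{ell}. \qed

\subsection{Three-manifolds}\label{sec.3d}

By Corollary~\ref{Kprop}, $\calK_n$ is an interval $[-c_n,c_n]$. For $m=n$, Theorem~\ref{LIMITS} therefore recovers \eqref{degree} and identifies $c_n$ with Gromov's constant.

Every $n$-form on $\bbR^{n+1}$ is the pull-back of its restriction to some hyperplane under the orthogonal projection onto that hyperplane. Applying Corollary~\ref{Kprop} to the inclusion and to the projection, we see that $\calK_{n+1}$ is the Euclidean ball of radius $c_n$. For $n=2$ this gives the following result.

\begin{corollary}
Let $M$ be a Riemannian rational homology $3$-sphere. Then Theorem~\ref{HOPF} holds with
$$
h_\pm=c_2^2\,\max\Bigl\{\pm\int_M\alpha\wedge d\alpha:\ \abs{d\alpha}\leq1\Bigr\}.
$$
\end{corollary}

On the unit round sphere $S^3$, the non-zero eigenvalues of $*d$ on $1$-forms are at least $2$ in absolute value. Hence
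$$
\Bigl\lvert\int\alpha\wedge d\alpha\Bigr\rvert\leq\frac12\int\abs{d\alpha}^2\leq\pi^2
\quad\text{if }\abs{d\alpha}\leq1.
$$
Equality holds for multiples of the two standard contact forms of opposite orientations, which have constant length. Thus $h_\pm=\pi^2c_2^2$ and
$$
\nu(L)=2\pi^2c_2^2L^4+o(L^4),\quad L\to\infty.
$$
In this special case the lower bound in Theorem~\ref{HOPF}(i) can also be obtained by composing the Hopf fibration with maps of $S^2$ of largest degree. Our result shows that such compositions are asymptotically optimal.

\begin{thebibliography}{99}

\bibitem{Adams}
{\sc J.~F.~Adams,}
\emph{On the non-existence of elements of Hopf invariant one,}
Ann. of Math. \textbf{72} (1960), 20--104.

\bibitem{BGM}
{\sc A.~Berdnikov, L.~Guth, F.~Manin,}
\emph{Degrees of maps and multiscale geometry,}
Forum Math. Pi \textbf{12} (2024).

\bibitem{BM}
{\sc A.~Berdnikov, F.~Manin,}
\emph{Scalable spaces,}
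Invent. Math. \textbf{229} (2022), 1055--1100.

\bibitem{CNS}
{\sc L.~Caffarelli, L.~Nirenberg, J.~Spruck,}
\emph{The Dirichlet problem for nonlinear second-order elliptic equations. I. Monge--Amp\`ere equation,}
Comm. Pure Appl. Math. \textbf{37} (1984), 369--402.

\bibitem{CDMW}
{\sc G.~R.~Chambers, D.~Dotterrer, F.~Manin, S.~Weinberger,}
\emph{Quantitative null-cobordism,}
J. Amer. Math. Soc. \textbf{31} (2018), 1165--1203.

\bibitem{DT}
{\sc L.~De~Rosa, R.~Tione,}
\emph{Fine properties of symmetric and positive matrix fields with bounded divergence,}
Adv. Math. \textbf{427} (2023).

\bibitem{Gr78}
{\sc M.~Gromov,}
\emph{Homotopical effects of dilatation,}
J. Differential Geom. \textbf{13} (1978), 303--310.

\bibitem{GrBook}
{\sc M.~Gromov,}
\emph{Metric structures for Riemannian and non-Riemannian spaces,}
Birkh\"auser, Boston, 1999.

\bibitem{IL}
{\sc T.~Iwaniec, A.~Lutoborski,}
\emph{Integral estimates for null Lagrangians,}
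Arch. Rational Mech. Anal. \textbf{125} (1993), 25--79.

\bibitem{Kuiper}
{\sc N.~H.~Kuiper,}
\emph{On $C^1$-isometric imbeddings. I, II,}
Indag. Math. \textbf{17} (1955), 545--556, 683--689.

\bibitem{Manin}
{\sc F.~Manin,}
\emph{Plato's cave and differential forms,}
Geom. Topol. \textbf{23} (2019), 3141--3202.

\bibitem{MW}
{\sc F.~Manin, S.~Weinberger,}
\emph{Integral and rational mapping classes,}
Duke Math. J. \textbf{169} (2020), 1943--1969.

\bibitem{Nash}
{\sc J.~Nash,}
\emph{$C^1$ isometric imbeddings,}
Ann. of Math. \textbf{60} (1954), 383--396.

\bibitem{Pansu}
{\sc P.~Pansu,}
\emph{Th\'eorie de l'homotopie quantitative,}
arXiv:2503.20335.

\bibitem{Riv}
{\sc T.~Rivi\`ere,}
\emph{Minimizing fibrations and $p$-harmonic maps in homotopy classes from $S^3$ into $S^2$,}
Comm. Anal. Geom. \textbf{6} (1998), 427--483.

\bibitem{Serre}
{\sc J.-P.~Serre,}
\emph{Groupes d'homotopie et classes de groupes ab\'eliens,}
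Ann. of Math. \textbf{58} (1953), 258--294.

\bibitem{Wh}
{\sc J.~H.~C.~Whitehead,}
\emph{An expression of Hopf's invariant as an integral,}
Proc. Nat. Acad. Sci. U.S.A. \textbf{33} (1947), 117--123.

\end{thebibliography}
\end{document}
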